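\documentclass[12pt,twoside]{article}
\usepackage{times}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\def\p{\partial}
\def\ve{\varepsilon}
\def\f{\frac}
\def\na{\nabla}
\def\la{\lambda}
\def\dl{\delta}
\def\ls{\lesssim}
\def\R{\mathbb R}
\def\C{\mathcal C}
\def\bT{\mathbf T}
\def\bn{\mathbf n}
\def\vs{\varsigma}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\sect}[1]{\vskip 0.5cm\centerline{\bf #1}\vskip 0.3cm}
\newcommand{\eop}{\hfill$\square$\bigskip}

\begin{document}

\title{The global stability of the catenoid for the 2-D timelike minimal surface equation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}\vskip 0.3cm

The catenoid is a static timelike minimal surface in the Minkowski space $\R^{1+3}$, and it has one exponentially growing mode. Its nonlinear stability up to this mode is known for axially symmetric perturbations. Without symmetry it is known for the analogues of the catenoid in three and more space dimensions. In two space dimensions the translation modes are resonances rather than eigenfunctions, and the neck can drift with a velocity that decays only logarithmically. We treat this case. For every small smooth compactly supported perturbation, with no symmetry, we prove that the adjustment of one real parameter gives a global smooth solution, which converges to the original catenoid modulo translations. The failure of the null conditions is confined to a neighborhood of the moving neck. Matching the solution there with the solution on the two ends gives a Volterra equation for the acceleration of the neck, and a large logarithm in this equation closes the continuous induction.

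\sect{\S 1. Introduction and main results}

We study the global existence of timelike hypersurfaces $\Sigma\subset\R^{1+3}$ with vanishing mean curvature. Where $\Sigma$ is a graph $x_3=u(t,x)$ with $x\in\R^2$, its equation is
$$
\Box u=\mathcal N(u)\equiv-\f{\p^iu\,\p^ju\,\p^2_{ij}u}{1+\p^ku\,\p_ku},\qquad \Box=\p_t^2-\Delta,\eqno{(1.1)}
$$
with indices raised by ${\rm diag}(-1,1,1)$. This is also the potential equation of the relativistic Chaplygin gas, and it satisfies both null conditions of [1].

A static solution which is not a graph is $\R\times\C$, where $\C$ is the catenoid
$$
X=(r\omega,\vs),\qquad r=\sqrt{1+y^2},\quad \sinh\vs=y\in\R,\quad \omega=(\cos\theta,\sin\theta).
$$
Its unit normal is $\nu=(\nu',\nu_3)=r^{-1}(-\omega,y)$. Fix $M\ge10$ and a function $\chi\in C_0^\infty(\C\cap\{r<M\})$ with $\chi\ge0$, $\chi\not\equiv0$. For small $t$ we write the slices of $\Sigma$ as $\Sigma_t=\{X+\phi(t,X)\nu(X)\}$ and pose the data
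$$
\phi(0)=\phi_0,\qquad \p_t\phi(0)=\phi_1+\la\chi,\qquad \phi_0,\phi_1\in C_0^\infty(\C\cap\{r<M\}),\quad\la\in\R.\eqno{(1.2)}
$$
For large $t$ a moving parametrization is needed. Let $\bn$ be a smooth unit vector field along $\C$ with $\bn\cdot\nu>0$ and $\bn={\rm sgn}(y)(0,0,1)$ for $r\ge3$. We write
$$
\Sigma_t=\{\Xi(t)+X+w(t,X)\bn(X):X\in\C\},\qquad \Xi=(\xi,h)\in\R^2\times\R,\eqno{(1.3)}
$$
and set $Dw=(\chi_1w,\p w)$, where $\chi_1(r)$ is a cut-off equal to $1$ for $r\le3$ and to $0$ for $r\ge4$.

Our main result is the following.

\medskip
{\bf Theorem 1.1.} {\it There are an integer $n_0$ and constants $C,\eta_0>0$ such that for each $\eta\in(0,\eta_0]$ the following holds with some $\ve>0$. If $\|\phi_0\|_{H^{n_0}}+\|\phi_1\|_{H^{n_0-1}}\le\ve$, then there is $\la\in[-\eta,\eta]$ for which the data (1.2) generate a smooth timelike minimal surface for all $t\ge0$. It has the form (1.3), where
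$$
|\dot\xi(t)|+\sup_{\C}\big(|Dw|+|\p Dw|\big)(t)\le C\min\Big\{\eta,\f1{\sqrt{\log(2+t)}}\Big\},
$$
$|\ddot\xi(t)|\le\eta(1+t)^{-1}$ and $|h(t)|\le C\eta(1+t)^{-1/5}$. In particular, $\Sigma_t-(\xi(t),0)$ converges to $\C$ in $C^2$ on compact sets as $t\to\infty$.}

\medskip
{\bf Remark 1.1.} {\it The stability of the plane was proved by Brendle [2] and Lindblad [12]. Krieger and Lindblad [11] began the study of the catenoid, for radial perturbations supported far from the neck. Donninger, Krieger, Szeftel and Wong [6] proved codimension one stability of $\C$ for perturbations with axial and reflection symmetry. These symmetries remove the translations, and also the effect of the closed geodesic at the waist. Without symmetry, codimension one stability of the $n$-dimensional catenoid was proved by L\"uhrmann, Oh and Shahshahani [13] for $n\ge5$, by Tang [16] for $n=4$, and by Oh and Shahshahani [15] for $n=3$. To our knowledge, the case $n=2$ of the classical catenoid has remained open.}

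\medskip
{\bf Remark 1.2.} {\it For $n\ge3$ the horizontal translation modes are square integrable, and the velocity of the neck converges at a polynomial rate. For $n=2$ they decay like $r^{-1}$ and are not in $L^2(\C)$. A formal linear computation then predicts $|\xi(t)|\sim t/\log t$. We neither use nor prove this asymptotic formula. The adjustment of one parameter is necessary because of the growing mode. We do not claim that $\la$ is unique.}

\medskip
Let us describe the proof. In outline it resembles the strategy of Ding, Witt and Yin [5] for 2-D Chaplygin gases with variable entropy, which builds on Godin [7]. In [5] the entropy does not decay and destroys the null structure. It is shown to stay in a fixed ball. Outside this ball the flow is governed by a scalar equation with both null conditions, which is used after a cut-off, while the interior is treated by separate decay estimates.

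Here the neck plays the role of the entropy. It does not stay in a fixed ball, but we show that it stays near a curve with acceleration $O(t^{-1})$. After a cut-off along this curve, each end solves a flat wave equation with a moving source and a cubic null form. We use pointwise estimates for this equation in place of the ghost weight of [1], [5]. A comparison with the flat equation by cut-offs is also used for 2-D exterior problems, as in [10].

Near the neck we work in space-time boxes whose size is a small power of $t$. In such a box the solution is an almost outgoing solution of the linearized equation, and it is therefore close to a space of ten explicit modes. Trapping only costs finitely many derivatives here, and these are recovered by interpolation.

Comparing the two descriptions gives a Volterra equation for the acceleration of the neck and the rate of change of its size. Its kernel is $1/(\tau+\rho)$ and its diagonal coefficient is $\log\rho$, where $\rho$ is a power of $t$. Kernels of this type occur in the modulation equations of the harmonic map heat flow [4]. We invert the equation by the positivity of its resolvent, a classical fact for log-convex kernels [14]. The conserved energy then bounds the velocity itself. The growing mode is removed by the usual shooting argument, as in [3], [13].

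In \S2 we construct the approximate solution and state the induction assumptions. The ends are treated in \S3 and the neck in \S4. In \S5 we derive the energy estimates and prove Theorem 1.1.

We use the following conventions.

$\w{s}=2+|s|$, $\p=(\p_t,\na)$, $q=t-|x|$, and $\bar\p=\na+\f{x}{|x|}\p_t$.

For functions of $(t,x)$ we write $r=|x-\xi(t)|$. For functions on $\C$ we write $x=\xi(t)+r\omega$. The two conventions agree on the ends.

$\p^*$ stands for all derivatives of order between $0$ and a fixed bound. In Lemma 2.2 this bound is a large absolute integer $K$. It decreases by an absolute amount at finitely many places afterwards.

The numbers $K$, $c_0$ (Lemma 4.3) and $C_*$ (Lemma 5.2) are absolute. We then choose, in this order, $\dl$ small, $N$ large, $\eta$ small and $T_0$ large. The constants in $\ls$ and $O(\cdot)$ may depend on $M,\chi,\dl,N$, but not on $\eta$, $T_0$ or time.

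\sect{\S 2. The construction of the approximate solution and some preliminaries}

The equation linearized at $\R\times\C$ is $P\phi=0$, where
$$
P=\p_t^2-J,\qquad J=\Delta_\C+2r^{-4}=r^{-2}(\p_\vs^2+\p_\theta^2+2r^{-2}).
$$
The solutions of $Jf=0$ with angular frequency $|m|\le1$ are spanned by
$$
\nu_3=y/r,\qquad \zeta=X\cdot\nu=\vs y/r-1,\qquad \nu'=-\omega/r,\qquad (y+\vs/r)\omega.\eqno{(2.1)}
$$
A direct computation also gives
$$
J\Upsilon=\nu',\qquad \Upsilon=-\Big(\f{\vs y}2+\f{\vs^2}{4r}-\f r4\Big)\omega.\eqno{(2.2)}
$$
The profile $1/r$ has no zero, $\nu_3$ has one zero, and $\zeta$ has two. By Sturm's theory, $-J$ has exactly one negative eigenvalue $-\mu^2$, and zero is not an eigenvalue. The normalized eigenfunction $g(y)$ is positive and even, and all its derivatives are $O(e^{-\mu r/2})$. Let $\Pi$ be the orthogonal projection onto $g^\perp$. If $P\Phi=F$, then $b=\int\Phi g$ solves $b''-\mu^2b=\int Fg$, and the energy identity gives
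$$
\|(\Pi\Phi,\Pi\p_t\Phi)(t)\|_{H^1\times L^2}\ls\w{t-t_1}\Big(\|(\Phi,\p_t\Phi)(t_1)\|_{H^1\times L^2}+\int_{t_1}^t\|F\|_{L^2}ds\Big).\eqno{(2.3)}
$$

The catenoid of size $a$ moving with horizontal velocity $\ell$ is
$$
x_3=\pm U_{\ell,a}(x-t\ell),\qquad U_{\ell,a}=a\,{\rm arcosh}\f{|x|_\ell}a,\qquad |x|_\ell^2=|x|^2+\f{(\ell\cdot x)^2}{1-|\ell|^2}.
$$
For $(\ell,a)$ near $(0,1)$, its slice at $t=0$ is $\{X+w_{\ell,a}(X)\bn\}$. Here $w_{\ell,a}=U_{\ell,a}-U_{0,1}$ for $r\ge3$.

We now attach parameters to $\Sigma$. Let $\mathsf d$ be the signed distance to $\C$. Let $\vartheta\ge0$ be a cut-off on $\R^3$ which is positive on the waist circle, is supported very near it, and has the symmetries of $\C$. For a surface $S$ whose neck is $C^1$-close to a translate of that of $\C$, define $\Xi_*(S)\in\R^3$ and $a_*(S)>0$ by
$$
\int_{(S-\Xi_*)/a_*}\vartheta\,\mathsf d\,(1,\na\mathsf d)\,dA=0.
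$$
The implicit function theorem applies. For a normal variation $\phi$ of $\C$, the first variations are
$$
\dl\Xi_{*j}=\f{\int\vartheta\phi\nu_j}{\int\vartheta\nu_j^2},\qquad \dl a_*=\f{\int\vartheta\phi}{\int\vartheta\zeta}.\eqno{(2.4)}
$$
For a slice of a moving catenoid, $\Xi_*$ is its center of symmetry and $a_*=a\,\mathsf a(\ell)$, where $\mathsf a$ is smooth and even with $\mathsf a(0)=1$.

Fix $\kappa\in C_0^\infty(0,1)$ with $\int\kappa=1$, $\int s\kappa\,ds=0$ and $\int e^{-\mu s}\kappa\,ds\ne0$. For $t\ge2$ put
$$
\Xi(t)=\int\kappa(s)\Xi_*(\Sigma_{t-s})ds,\qquad \ell=\dot\xi,\qquad a(t)=\f1{\mathsf a(\ell(t))}\int\kappa(s)a_*(\Sigma_{t-s})ds.\eqno{(2.5)}
$$
For $t\le2$ we multiply $\Xi$ and $a-1$ by a fixed cut-off, so that $\Xi=0$ and $a=1$ for $t\le1$. We always keep $\ell=\dot\xi$. Formula (2.5) returns the true parameters of a moving catenoid.

The approximate solution is $w_{\ell(t),a(t)}$. We set
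$$
p=(\ell,a,h),\qquad \psi=w-w_{\ell(t),a(t)}.
$$
The two ends are graphs $x_3=\pm u_\pm(t,x)$, where
$$
u_\pm=\pm h+U_{\ell,a}(x-\xi)+\psi\qquad\text{for }r\ge3.\eqno{(2.6)}
$$
Causal curves of $\Sigma$ are causal in $\R^{1+3}$. Hence $u_\pm=U_{0,1}(x)$ for $|x|\ge t+M$.

We make the following assumptions on an interval $[0,T]$ with $T\ge T_0$:
\begin{align*}
&|\ell|+|a-1|\le\eta,\qquad |\p_t^j\dot p|\le\eta\w t^{-1}\quad(0\le j\le N+3),\tag{2.7}\\
&|D\psi|\le\eta\w t^{-\f12+\dl}\w q^{-\f12},\qquad |\p^jD\psi|\le\eta\w t^{C_*}\quad(j\le N),\qquad |x|\le t+M,\tag{2.8}\\
&|\bar\p\psi|\le\eta\w t^{-\f34+\dl}\w q^{-\f14},\qquad t/2+5\le|x|\le t+M,\tag{2.9}\\
&|t\,\ddot a(t)|\le\eta^{3/2},\qquad t\ge T_0.\tag{2.10}
\end{align*}
In (2.9), $\psi$ is regarded as a function of $(t,x)$ on each end. We use the standard local existence, continuation and continuous dependence theorems for quasilinear wave equations ([9], Chapter 6). They apply in local graph coordinates.

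\medskip
{\bf Lemma 2.1.} {\it Let $n_0\ge N+10$ be odd. For a suitable constant $C_0$, put $\la_0=C_0\eta^{3/2}T_0^{-1}e^{-\mu T_0}$ and $\ve=\la_0^2$. For $|\la|\le\la_0$ the solution exists on $[0,T_0]$, and there
$$
\|(\phi,\p_t\phi)(t)\|_{H^{n_0}\times H^{n_0-1}}\ls\la_0e^{\mu t}\ls\eta^{3/2}\w t^{-1}.\eqno{(2.11)}
$$
On this interval (2.7)--(2.9) hold with $\eta/2$ in place of $\eta$, and $|\ddot a|\ls\eta^{3/2}\w t^{-1}$. For $\la=\pm\la_0$ the numbers $T_0\ddot a(T_0)$ have opposite signs and modulus greater than $\eta^{3/2}$.}

\medskip
{\bf Proof.} We follow the bootstrap of Guo and Strauss [8]. Write $\|\phi\|_j=\|(\phi,\p_t\phi)\|_{H^j\times H^{j-1}}$. The function $\phi$ solves a quasilinear wave equation with linear part $P$ on a manifold of bounded geometry. Commute it with $(1-\Delta_\C)^{(n_0-1)/2}$. While $\|\phi\|_{n_0}$ is small, we obtain an energy $E\sim\|\phi\|_{n_0}^2$ with
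$$
E'\ls\|\phi\|_{n_0}^3+\|\phi\|_{n_0}\|\phi\|_{n_0-1}.
$$
By interpolation, $E'\le\mu E+C\|\phi\|_1^2$. So a bound $\|\phi\|_1\ls\la_0e^{\mu t}$ implies (2.11).

The linear group is $O(e^{\mu t})$ in each norm $\|\cdot\|_j$. Duhamel's formula and (2.3) therefore give
$$
\Big\|\phi-\f{\la}{2\mu}\Big(\int\chi g\Big)e^{\mu t}g\Big\|_1\ls\la_0\w t+\la_0^2e^{2\mu t}.
$$
Since $\la_0e^{\mu T_0}$ is small, this closes the bound for $\|\phi\|_1$.

By (2.4) and (2.5), $\ddot a(T_0)=c_1\la e^{\mu T_0}+O(T_0^{-2})$ with a constant $c_1\ne0$. Take $C_0=2/|c_1|$. The remaining claims follow from (2.11), the equation, Sobolev's inequality and $|\p_{\ell,a}w_{\ell,a}|\ls\log\w r$.\eop

From now on (2.7)--(2.10) are assumed.

\medskip
{\bf Lemma 2.2.} {\it For $|x|\le t+M$,
$$
|\p^*D\psi|\ls\eta\w t^{-\f12+2\dl}\w q^{-\f12}.\eqno{(2.12)}
$$
If moreover $|x|\ge t/2$ and $r\ge5$, then $|\bar\p\p^*\psi|\ls\eta\w t^{-\f34+2\dl}\w q^{-\f14}$.}

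\medskip
{\bf Proof.} For $t\le T_0$ use (2.11). For later times use $\|f\|_{C^j}\ls\|f\|_{C^0}^{1-j/N}\|f\|_{C^N}^{j/N}$ on unit cubes lying in the past of the given point, with $N\ge K(C_*+1)/\dl$. On a part of a cube with $|x|\ge t+M$, $\psi$ is explicit and $\p^j\p\psi=O(\eta t^{-1}\log t)$. The commutators of $\bar\p$ with $\p$ have coefficients $O(t^{-1})$.\eop

\sect{\S 3. Analysis on the ends and near the light cone}

Let $\chi_0$ be a radial cut-off equal to $0$ for $|x|\le4$ and to $1$ for $|x|\ge5$. Put $V_{\ell,a}=\chi_0U_{\ell,a}$ and
$$
v_\pm=\pm h+V_{\ell,a}(x-\xi)+\chi_0(x-\xi)\psi.
$$
These functions are defined for all $x\in\R^2$, and $v_\pm=u_\pm$ for $r\ge5$. We cut off $v_\pm-V_{0,1}$ on $0\le t\le1$, so that $v_\pm=V_{0,1}$ for $t\le0$. We often omit the index $\pm$.

Set $f_{\ell,a}=((\ell\cdot\na)^2-\Delta)V_{\ell,a}$. Then
$$
|\na^j\p_{\ell,a}^if_{\ell,a}|\ls\w x^{-4-j},\qquad \int f_{\ell,a}dx=-2\pi Q,\qquad Q=a\sqrt{1-|\ell|^2}.\eqno{(3.1)}
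$$
Write
$$
\Box v=f=f_{\ell(t),a(t)}(x-\xi(t))+f'.
$$
Let $G=(2\pi)^{-1}(t^2-|x|^2)_+^{-1/2}1_{t>0}$. In a convolution evaluated at $(t,x)$, we denote the source point by $(s,\tilde x)$ and put
$$
\tau=t-s,\qquad z=x-\tilde x,\qquad d=\w{\tau-|z|},\qquad x'=x-\xi(t),\qquad x''=\tilde x-\xi(s).
$$

{\bf Lemma 3.1.} {\it For $1\le j\le4$,
$$
|\p^jG*F|(t,x)\ls\int_{\tau\ge0,\ |z|\le\tau+1}\w\tau^{-\f12}d^{-\f12-j}|\p^*F|(s,\tilde x)\,ds\,d\tilde x.\eqno{(3.2)}
$$
If one of the $j$ derivatives is a bounded constant vector field $Y=Y^0\p_t+Y'\cdot\na$, the integrand may be multiplied by
$$
\min\big\{1,\ \w\tau^{-1}(|Y^0\tau-Y'\cdot z|+d)\big\}.\eqno{(3.3)}
$$}

{\bf Proof.} Cutting off $(tx_1x_2)^61_{t,x_1,x_2>0}$ shows that the Dirac mass is a finite sum $\sum\p^\beta k_\beta$, with $k_\beta\in C^5$ supported in $[0,\f14]^3$. So it suffices to estimate $\p^j(G*k)$ for such a function $k$. If $\tau-|z|\ge2$, differentiate $G$. Otherwise differentiate $k$ and integrate $G$ over a unit cube. This gives (3.2).

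For (3.3), let $\tau\ge1$ and write
$$
\tau Y=(Y^0\tau-Y'\cdot z)\p_\tau+\sum Y^iL_i,\qquad L_i=\tau\p_i+z_i\p_\tau.
$$
Since $L_iG=0$, we have $L_i(G*k)=G*L_ik$, and the same kernel bounds apply.\eop

By (3.2) and (3.1), $\p G*f$ converges absolutely. It equals $\p v$. Indeed, $v-V_{0,1}$ vanishes in the past. For a uniformly moving profile $V_{\ell,a}(x-t\ell)$, the corresponding identity holds because both sides are functions of $x-t\ell$ which vanish at infinity and solve the same elliptic equation.

For $s\ge0$ define
\begin{align*}
F_1&=1_{|\tilde x|\le s/2}\w s^{-1+6\dl}\w{x''}^{-2},\\
F_2&=\w{\tilde x}^{-\f{17}{10}}\w{s-|\tilde x|}^{-\f54}\w{(|\tilde x|-s)_+}^{-\f14},
\end{align*}
and put $F_1=F_2=0$ for $s<0$.

\medskip
{\bf Lemma 3.2.} {\it If $|\p^*F|\le F_1+F_2$, then for $|x|\le t+M$
$$
|\p G*F|\ls\w r^{-\f12}\w q^{-1+7\dl}+\w t^{-\f12}\w q^{-\f7{10}}.\eqno{(3.4)}
$$
If also $|x|\ge t/2+5$, then $|\bar\p G*F|\ls\w t^{-3/4}\w q^{-1/4}$.}

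\medskip
{\bf Proof.} Put $e=x/|x|$. On the domain of integration,
$$
|\tau e-z|^2\le2\tau(\tau-e\cdot z+1)+1,\qquad \tau-|z|\le\tau-e\cdot z\le q+|\tilde x|-s.
$$
So for $\bar\p$ the factor (3.3) is $\ls(\w q\w{(|\tilde x|-s)_+}/\w\tau)^{1/4}$. It remains to estimate the integral (3.2) with $j=1$ and with $\w\tau^{-\beta}$ in place of $\w\tau^{-1/2}$, for $\beta=\f12$ and $\beta=\f34$. The last factor of $F_2$ may be dropped.

On the support of $F_1$ we have $\w q\sim d+s$ and $|x''|\ls\w q$. Hence
$$
\w s^{-1+6\dl}d^{-\f32}\ls\w q^{-1+6\dl}\big(d^{-\f32}+\w s^{-\f32}\big).
$$
Also $\w\tau\gtrsim\w{x'-x''}$. For fixed $x''$, the $s$-derivative of $\tau-|z|$ lies in $[-2,-\f12]$. Integrating first in $s$, we get the bound
$$
\w q^{-1+6\dl}\int_{|x''|\ls\w q}\w{x''}^{-2}\w{x'-x''}^{-\beta}dx''\ls\w r^{-\beta}\w q^{-1+7\dl}.\eqno{(3.5)}
$$

For $F_2$, put $\sigma=|\tilde x|+|z|$. Integration in $s$ gives the bound
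$$
\int\w z^{-\beta}\w{\tilde x}^{-\f{17}{10}}\w{t-\sigma}^{-\f54}d\tilde x.
$$
The set $\sigma\le1$ contributes $O(\w t^{-5/4})$. Elsewhere we use elliptic coordinates with foci $0$ and $x$:
$$
d\tilde x=\f{|\tilde x||z|\,d\sigma\,d\varphi}{\sqrt{\sigma^2-|x|^2}},\qquad 2|\tilde x|=\sigma-|x|\cos\varphi\gtrsim\sigma-|x|+\sigma\varphi^2,\qquad|\varphi|\le\pi.
$$
Since $|z|\le\sigma$ and $\int|\tilde x|^{-7/10}d\varphi\ls\sigma^{-1/2}(\sigma-|x|)^{-1/5}$, the integral is bounded by
$$
\int_{\max(1,|x|)}^\infty\sigma^{-\beta}(\sigma-|x|)^{-\f7{10}}\w{t-\sigma}^{-\f54}d\sigma\ls\w t^{-\beta}\w q^{-\f7{10}}+1_{|x|\le t/2}\w t^{-\f54}.
$$
Both claims follow.\eop

Let $\mathcal U$ be the solution of $\Box\mathcal U=f_{\ell(t),a(t)}(x-\xi(t))$ which equals $V_{0,1}$ for $t\le1$. It is the same for both ends.

\medskip
{\bf Lemma 3.3.} {\it We have $|\p^*f'|\ls\eta(F_1+F_2)$. For $|x|\le t+M$,
$$
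|\p^*\p(v_\pm-\mathcal U)|\ls\eta\big(\w r^{-\f12}\w q^{-1+7\dl}+\w t^{-\f12}\w q^{-\f7{10}}\big).\eqno{(3.6)}
$$
If in addition $t\ge T_0/2$, then
\begin{align*}
&|\p\psi|\ls\eta t^{-\f12}\w q^{-\f12}\log t&&\text{for }r\ge t^{14\dl},\tag{3.7}\\
&|\bar\p\psi|\ls\eta t^{-\f34}\w q^{-\f14}\log^2t&&\text{for }|x|\ge t/2+5,\tag{3.8}\\
&|\p u_\pm|+|\p^2u_\pm|\ls\eta t^{-\f12}&&\text{for }|x|\ge t/2.\tag{3.9}
\end{align*}}

{\bf Proof.} For $|x|\ge t+M$ we have $f'=f_{0,1}(x)-f_{\ell,a}(x-\xi)=O(\eta|x|^{-4})$. Inside the cone, the bound for $f'$ follows from (2.11) if $t\le T_0/2$, since $\la_0e^{\mu T_0/2}$ is exponentially small in $T_0$. Let $t\ge T_0/2$.

For $r\le5$, use (2.7) and (2.12). For $r\ge5$ and $|x|\le t/2$, the derivatives of $u$ differ by $O(\eta t^{-1+2\dl})$ from those of the uniformly moving catenoid with the current parameters. The latter are $O(r^{-1})$ and satisfy (1.1). As $\mathcal N$ is cubic,
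$$
|\p^*f'|\ls(r^{-1}+t^{-1+2\dl})^2\eta t^{-1+2\dl}\ls\eta F_1.
$$
For $|x|\ge t/2$ we use the null structure
$$
|\p^ju_1\,\p_ju_2|\ls|\bar\p u_1||\p u_2|+|\p u_1||\bar\p u_2|.
$$
By (2.6), $u$ obeys the same bounds as $\psi$ in Lemma 2.2 in this region. Thus $|\p^*f'|\ls\eta t^{-7/4+6\dl}\w q^{-5/4}\ls\eta F_2$. Now (3.6) follows from Lemma 3.2.

It remains to estimate $\mathcal U$. In the spatial Fourier variable $k$, put
$$
Z_\pm=(\p_t\pm i|k|)\widehat{\mathcal U},\qquad B_\pm=\f{i\hat f_{\ell,a}(k)}{k\cdot\ell\pm|k|}.
$$
The transform of $\p\mathcal U$ is $\f12\sum_\pm(1,\pm k/|k|)Z_\pm$. Replacing $Z_\pm$ by $e^{-ik\cdot\xi}B_\pm$ in this expression gives the transform of
$$
\mathbf V=(-\ell\cdot\na V_{\ell,a},\na V_{\ell,a})(x-\xi).
$$
Duhamel's formula and $\dot\xi=\ell$ yield
$$
Z_\pm-e^{-ik\cdot\xi(t)}B_\pm=-\int_0^te^{\pm i(t-s)|k|-ik\cdot\xi(s)}\big(\dot\ell\cdot\p_\ell+\dot a\,\p_a\big)B_\pm\,ds.
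$$
By (3.1), on each ray the functions $|k|\p_{\ell,a}B_\pm$ are $C^1$ up to $|k|=0$ and rapidly decreasing. Invert the Fourier transform in polar coordinates, with $e=\mp k/|k|$, and integrate by parts once in $|k|$. We obtain
\begin{align*}
|\na^j(\p\mathcal U-\mathbf V)|&\ls\int_{S^1}\int_0^t\f{\eta\,ds\,de}{\w s\w{t-e\cdot x-s+e\cdot\xi(s)}}\\
&\ls\eta\int_{S^1}\f{\log\w{t-e\cdot x}}{\w{t-e\cdot x}}\,de\ls\eta\w t^{-\f12}\w q^{-\f12}\log\w q.\tag{3.10}
\end{align*}
The last step uses $\w{t-e\cdot x}\sim\w q+t\varphi^2$, where $\varphi$ is the angle between $e$ and $x$.

For the component $\bar\p$, the integrand has the additional factor $|e-x/|x||\le|\varphi|$. The bound is then $\eta t^{-1}\log^2t$.

Finally, for $r\ge5$ we have $\p\psi=\p v-\mathbf V+O(\eta t^{-1}\log t)$. So (3.7) and (3.8) follow from (3.6), (3.10) and Lemma 3.2. The same estimates give (3.9) for $\p u$ and $\na\p u$, and (1.1) gives it for $\p_t^2u$.\eop

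We next show that the solution is almost outgoing near the neck. Fix $t_0\in[T_0/2,T]$ and put
$$
A=t_0^{-1+7\dl},\qquad R=t_0^{1/100},\qquad(\ell_0,a_0)=(\ell,a)(t_0).
$$
Let $\Sigma^0$ be the uniformly moving catenoid with parameters $(\ell_0,a_0)$ and center $\Xi^0(t)=\Xi(t_0)+(t-t_0)(\ell_0,0)$. A superscript $0$ refers to $\Sigma^0$. In the parametrizations (1.3), the displacement from $\Sigma^0$ to $\Sigma$ is
$$
\Xi(t)-\Xi^0(t)+\big(w_{\ell(t),a(t)}-w_{\ell_0,a_0}+\psi\big)\bn.\eqno{(3.11)}
$$
In the rest of \S3 and in \S4, $a_0\phi$ denotes the component of (3.11) along the unit normal of $\Sigma^0$.

A translation, a boost and a dilation map $\Sigma^0$ to $\R\times\C$, with its center at time $t_0$ going to the origin. We regard $\phi$ as a function of these {\it rest coordinates}. It is defined on
$$
\Omega_R=\{-R\le t\le-\ell_0\cdot r\omega,\ r\le R\}.
$$
Let $\phi^{\rm odd}$ be the part of $\phi$ which is odd in $y$, and let $L=\p_t+{\rm sgn}(y)\p_y$.

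\medskip
{\bf Lemma 3.4.} {\it In the rest coordinates, with $\Psi=r^{1/2}\p_t^8\phi$, we have on $\Omega_R$
\begin{align*}
&|\p^*P\phi|\ls AR^{-10},\tag{3.12}\\
&|\p^*\phi|\ls A(r+|t|)^2r^{-1},\qquad|\phi^{\rm odd}|\ls A(r+|t|)^2r^{-3/2},\tag{3.13}\\
&|\p_t^*\Psi|+r^{1/2}|L\p_t^*\Psi|\ls A.\tag{3.14}
\end{align*}}

{\bf Proof.} By (2.7) and (2.12), the displacement (3.11) and its derivatives obey the first bound in (3.13). In particular they are $O(AR^2)$. Both surfaces are minimal, and the first variation of the mean curvature involves only the normal component. So $\p^*P\phi=O(A^2R^4)$, which gives (3.12). Likewise, for $r\ge6$,
$$
a_0\phi=\f{|y|}r(u_\pm-u_\pm^0)+O(A^2R^4),\eqno{(3.15)}
$$
and this identity may be differentiated.

From here on we use the original coordinates. Let
$$
\bT=\p_t+\ell_0\cdot\na,\qquad W=100R^2,\qquad B_W=\{t_0-W\le t\le t_0,\ r\le W\}.
$$
The field $\bT$ is a constant multiple of the time derivative in the rest coordinates.

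By (3.6), $|\p(v_+-v_-)|\ls A\w r^{-1/2}$ in $B_W$. Also $v_+-v_-=2h$ for $r\le4$. Integrate radially at time $t_0$ and then along $\bT$. With (3.15), this gives the second bound in (3.13).

For bounded $r$, (3.14) follows from (3.11), (2.7) and (2.12). For large $r$ we proceed in three steps.

{\it Step 1.} By (2.7), (3.1) and Lemma 3.3,
$$
|\p^*\bT^2f|\ls F_1+F_2+\min\{1,(t_0-s)/t_0\}^2\w{x''}^{-4}.
$$
For $(t,x)\in B_W$ we have $t_0-s\ls W+|x''|+d$ on the domain of (3.2). So the last term is $\ls(Wd/t_0)^{3/2}\w{x''}^{-5/2}$. Apply Lemma 3.1 with $j=3$ to $\bT^5v=\bT^3G*\bT^2f$. The last term contributes $O((W/t_0)^{3/2})$, and the other two are covered by Lemma 3.2. Hence
$$
|\p^*\bT^5v|\ls A\w r^{-1/2}\quad\text{in }B_W.\eqno{(3.16)}
$$

{\it Step 2.} For $r\ge5$ we have $f=\mathcal N(u)$. In $\bT^5\mathcal N(u)$, the terms linear in $\p\bT^5u$ and $\p^2\bT^5u$ have coefficients $O(r^{-2})$. Every other term contains at least two factors of the form $\p^*\p\bT u=O(AW)$. Therefore (3.16) gives $|\p^*\bT^5f|\ls A\w r^{-5/2}$ in $B_W$.

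{\it Step 3.} Fix a point with $5\le r\le2R$ and $t_0-2R\le t\le t_0$. Let $Y$ be the constant null vector which is outgoing and radial at this point in the rest coordinates. Apply Lemma 3.1 with $j=4$ to $Y\bT^8v=Y\bT^3G*\bT^5f$.

The quantity $Y^0\tau-Y'\cdot z$ is Lorentz invariant. Computing it in the rest coordinates shows that it is $O(|x''|+d)$ for sources in $B_W$. These sources therefore contribute at most
$$
CA\int\w{x''}^{-\f52}\w{x'-x''}^{-\f12}\min\{1,\w{x''}/r\}\,dx''\ls Ar^{-1}.
$$
For sources outside $B_W$, either $|x''|\gtrsim W$ or $d\gtrsim W$. We use the source bound of Step 1. The tail of (3.5), or a spare factor $d^{-1}$, bounds the contribution of $F_1$ by $CAW^{-1/2}$. The other two terms contribute $O(t_0^{-6/5})$.

Thus $|Y\bT^8v|\ls A/r$, and the same holds with additional factors $\bT$. Together with (3.15) and (3.16), this proves (3.14).\eop

\sect{\S 4. Analysis near the neck and a crucial estimate of the parameters}

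For the Fourier mode $e^{im\theta}$, conjugation by $r^{1/2}$ turns $-J$ into
$$
H_m=-\p_y^2+\mathcal V_m,\qquad\mathcal V_m=\f{m^2-\f14}{r^2}-\f5{4r^4}.
$$
Let $\Pi_m$ be its spectral projection onto $(0,\infty)$. By \S2, $\Pi_m$ is the identity for $m\ne0$, and $\Pi_0$ removes only $r^{1/2}g$.

\medskip
{\bf Lemma 4.1.} {\it There is an absolute integer $k_0$ with the following property. Let $F\in C_0^\infty(\R^2)$ vanish for $t\ge t_1$, and let $\Psi$ be the forward solution of $(\p_t^2+H_m)\Psi=F$. Then for $t\ge t_1$ and all $y$,
$$
|\p_t^{k_0}\Pi_m\Psi(t,y)|\ls\w m^{k_0}\sum_{j\le2k_0}\|\p_t^jF\|_{L^1_yL^2_t}.
$$}

{\bf Proof.} We use one-dimensional scattering theory for integrable potentials ([17], Chapter 5). The positive spectrum is absolutely continuous, and
$$
\varphi(H_m)\Pi_m(y,y')=\f1{2\pi}\sum_\pm\int_0^\infty\varphi(\tau^2)e_\pm(y,\tau)\overline{e_\pm(y',\tau)}\,d\tau.
$$
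Here $H_me_\pm=\tau^2e_\pm$. At each end, $e_\pm$ is asymptotic to a combination of $e^{i\tau y}$ and $e^{-i\tau y}$ with coefficients of modulus at most $1$. We claim that $e=e_\pm$ satisfies
$$
|e|\ls\w m^C(\tau+\tau^{-1})^C.\eqno{(4.1)}
$$

For $|m|\le1$, the function $\mathcal E=|e'|^2+(\tau^2+r^{-2})|e|^2$ satisfies $|\mathcal E'|\ls r^{-1}(1+\tau r)^{-1}\mathcal E$. The integral of this coefficient is $O(\log(2+1/\tau))$, and Gronwall's inequality from infinity gives (4.1).

For $|m|\ge2$ we have $\mathcal V_m>0$ and $-{\rm sgn}(y)\mathcal V_m'\ge2|y|r^{-4}$. Now put $\mathcal E=|e'|^2+(\tau^2-\mathcal V_m)|e|^2$. Then $\mathcal E'=-\mathcal V_m'|e|^2$, so $\mathcal E\le4\tau^2$ everywhere.

Suppose that $m_0=\sup|e|>3$. The supremum is then attained at some $y_0$, say $y_0\ge0$, with $\mathcal V_m(y_0)\ge\tau^2/2$. Hence $y_0\le2|m|/\tau$. From $(|e|^2)''(y_0)\le0$ we also get $\mathcal V_m(y_0)\le\tau^2$. So on $[y_0,\infty)$ we have $\mathcal E\ge0$ and $|e'|\le2\tau$. It follows that
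$$
\f{m_0^2}4\int_{y_0}^{y_0+1/(2\tau)}\f{2y}{r^4}dy\le\int_{y_0}^\infty\mathcal E'dy\le4\tau^2,
$$
which proves (4.1).

For $t\ge t_1$, Duhamel's integral extends over the whole support of $F$. With $\hat F$ the Fourier transform in time, the spectral formula gives
$$
|\p_t^{k_0}\Pi_m\Psi|\ls\w m^{2C}\int_\R|\tau|^{k_0-1}(|\tau|+|\tau|^{-1})^{2C}\|\hat F(\tau)\|_{L^1_y}d\tau.
$$
Take $k_0\ge2C+1$, and apply the Cauchy--Schwarz and Minkowski inequalities and Plancherel's theorem.\eop

{\bf Lemma 4.2.} {\it There is an absolute constant $c>0$ with the following property. Let $|\ell_0|\le\f1{20}$, let $R$ be large, and let $\phi$ satisfy (3.12)--(3.14) on $\Omega_R$ with $A=1$. Then there are $c_1\in\R^3$, $c_3,\alpha\in\R^2$ and $c_2,\alpha_0,\beta\in\R$ such that
$$
\phi=c_1\cdot\nu+c_2\zeta+t\,c_3\cdot\nu'+\alpha\cdot\Big(\f{t^2}2\nu'+\Upsilon\Big)+\alpha_0t\zeta+\beta e^{\mu t}g+O(R^{-c})\eqno{(4.2)}
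$$
in $C^2(\Omega_{R^c})$. Only an absolute number of derivatives is needed in the hypotheses.}

\medskip
{\bf Proof.} The constant $c$ may decrease from line to line. Put $k=k_0+8$ and $S=R^{1/2}/10$.

{\it Step 1. Decay of each angular mode.} The region $t\le-r/10$ is invariant under rotations and contains the backward light cones of its points. In this region the Fourier coefficients $\Psi_m$ satisfy
$$
(\p_t-{\rm sgn}(y)\p_y)L\Psi_m=-\mathcal V_m\Psi_m+O(R^{-9}).
$$
Integrate along incoming characteristics from $|y|=R/2$ and use (3.14). For $r,|t|\le R^{1/2}$ this gives
$$
|L\p_t^*\Psi_m|\ls R^{-1/2}+\w m^2r^{-1}\ls\w m^2r^{-1}.\eqno{(4.3)}
$$

Let $\Theta=\Theta((t-r)/S)$ vanish for $t-r\le-2S$ and equal $1$ for $t-r\ge-S$. With $r'=dr/dy$,
$$
[\p_t^2+H_m,\Theta]\Psi_m=\f{2\Theta'}S(\p_t+r'\p_y)\Psi_m+\Big(\f{\Theta''}{S^2r^2}+\f{\Theta'}{Sr^3}\Big)\Psi_m.
$$
Multiply this expression by a cut-off in $t/S$ which equals $1$ for $t\le-S/3$ and $0$ for $t\ge-S/4$, and call the result $F$. It is supported in $-2S\le t\le-S/4$, $r\le2S$. By (4.3),
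$$
\|\p_t^*F\|_{L^1_yL^2_t}\ls\w m^2S^{-1/2}\log S.
$$

Consider a point with $-S/10\le t\le-r/10$ and $r\le S/10$. Its backward cone meets the support of $\Theta'$ only in $t\le-S/3$. So at this point $\p_t^{k_0}\Psi_m$ is the sum of two forward solutions. One has source $\p_t^{k_0}F$. The other has a source which is $O(R^{-9})$ in these backward cones and is extended by zero. By Lemma 4.1 and the energy inequality, the $\Pi_m$ part of the sum is $O(\w m^CS^{-1/3})$.

For $m=0$ there remains a term $b(t)r^{1/2}g$, where $b''-\mu^2b=O(R^{-8})$ on $[-S/10,-1]$. Evaluating at $y=0$ shows that $|b|\ls1$ on this interval. Hence $|b|\ls R^{-8}+e^{\mu t}+e^{-\mu(t+S/10)}$. We conclude that
$$
|\p_t^k\phi_m|\ls\w m^CS^{-1/3}+e^{\mu t}\qquad\text{for }-S/20\le t\le-\max(1,r/10),\quad r\le S/10.\eqno{(4.4)}
$$

{\it Step 2. Summation and extension.} Let $R_1=R^{\gamma_1}$, with absolute constants $0<\gamma_1\ll\gamma_2\ll1$. On $|t+R_1|\le1$, $r\le6R_1$, use (4.4) for $|m|\le R^{\gamma_2}$. For the other $m$, use $|\p_t^k\phi_m|\ls R_1^Cm^{-2}$, which follows from (3.13). We get $\p_t^k\phi=O(R^{-\gamma_2/2})$ there. By interpolation with (3.13), its first derivatives are $O(R^{-\gamma_2/5})$.

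Cut off the Cauchy data of $\p_t^k\phi$ at $t=-R_1$ to $r\le5R_1$. Extend $P\p_t^k\phi$ by zero outside $\Omega_R\cap\{r\le10R_1\}$, and solve the linear equation up to $t=R_1$. The top of $\Omega_{R_1}$ is spacelike, so this solution equals $\p_t^k\phi$ on $\Omega_{R_1}$.

By (2.3), its $\Pi$ part is $O(R^{-c})$ in $L^2$. Its $g$ coefficient solves $b''-\mu^2b=O(R^{-8})$ with initial data $O(R^{-c})$. So it equals $\beta\mu^ke^{\mu t}+O(R^{-c})$ for some $\beta$, and (3.13) gives $|\beta|\ls1$.

On $\Omega_R$, the derivatives of $e^{\mu t}g$ are $O(e^{-\mu r/4})$. Hence $\phi^s=\phi-\beta e^{\mu t}g$ still satisfies (3.12) and (3.13). By interpolation, $\p_t^k\phi^s=O(R^{-c})$ pointwise on $\Omega_{R_1}$.

{\it Step 3. Classification.} Call a function {\it negligible} if it is $O(R^{-c}(r+|t|)^C)$ on $\Omega_{R^c}$ for some absolute $c,C>0$. If a negligible function has polynomially bounded higher derivatives, interpolation shows that its lower derivatives are negligible. Taylor's formula in $t$, centered at $t=-r$, shows that
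$$
\phi^s-\sum_{j<k}\f{t^j}{j!}\phi_{(j)}(X)
$$
is negligible, together with its derivatives up to order five, for suitable functions $\phi_{(j)}$. By (3.12), each $J\phi_{(j)}-\phi_{(j+2)}$ is negligible.

Recover the coefficients of this polynomial from its values on $-2\Lambda\le t\le-\Lambda$, where $\Lambda\ge r$. By (3.13),
$$
|\phi_{(j)}|\ls\Lambda^{2-j}r^{-1}+R^{-c}\Lambda^C,\qquad|\phi_{(j)}^{\rm odd}|\ls\Lambda^{2-j}r^{-3/2}+R^{-c}\Lambda^C.
$$
Taking for $\Lambda$ a small power of $R$ shows that $\phi_{(j)}$ is negligible for $j\ge3$. Taking $\Lambda=r$ gives, up to negligible terms,
$$
|\phi_{(j)}|\ls r^{1-j},\qquad|\phi_{(j)}^{\rm odd}|\ls r^{\f12-j},\qquad j=0,1,2.\eqno{(4.5)}
$$

Let $n(\vs)$ be the $L^2_\theta$ norm of the part of $\phi_{(j)}$ with $|m|\ge2$. Treat $j=2,1,0$ in this order. On $r\le\Lambda$ we then have, in the sense of distributions,
$$
n''\ge(4-2r^{-2})n-CR^{-c}\Lambda^C.
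$$
The function $r^2$ solves the corresponding homogeneous equation, and $4-2r^{-2}\ge2$. The maximum principle and (4.5) give $n\ls r^2/\Lambda+R^{-c}\Lambda^C$. So these parts are negligible.

For $|m|\le1$, integrate the ordinary differential equations from $y=0$. Up to negligible terms, $\phi_{(2)}$ and $\phi_{(1)}$ are combinations of the functions (2.1). Now evaluate (4.5) at a radius which is a small power of $R$. Any even or odd mode growing faster than (4.5) allows must have a coefficient $O(R^{-c})$. This leaves
$$
\phi_{(2)}=\alpha\cdot\nu',\qquad\phi_{(1)}=c_3\cdot\nu'+\alpha_0\zeta.
$$
By (2.2), $\phi_{(0)}-\alpha\cdot\Upsilon$ is also a combination of the functions (2.1). The bound for its odd part excludes $(y+\vs/r)\omega$. Shrinking the region gives (4.2).\eop

We now return to the nonlinear problem. Apply Lemma 4.2 to $\phi/A$. Since $\dl$ is small, there is an absolute $c_0\in(0,\f1{100})$ such that (4.2) holds for $\phi$ on $\Omega_{4t_0^{c_0}}$ with error $O(t_0^{-1-c_0})$.

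\medskip
{\bf Lemma 4.3.} {\it For $t_0\in[T_0/2,T]$, the following estimates hold at $t=t_0$ in the original coordinates:
\begin{align*}
&|\dot h|+\sum_{1\le j\le N+3}|\p_t^j\dot p|\ls\eta^{3/2}t^{-1},\qquad|\dddot a-\mu\ddot a|\ls\eta^2t^{-1},\tag{4.6}\\
&|D\psi|+|D\p_tw|\ls\eta t^{-1}\log\w r\qquad\text{for }r\le2t^{c_0},\tag{4.7}\\
&\p(v-v^0)=\big(\dot a,-\tfrac12\dot\ell\big)\log\w r+O\big(t^{-1}(1+\eta^{3/2}\log t)\big)\qquad\text{for }r\le2t^{c_0}.\tag{4.8}
\end{align*}}

{\bf Proof.} Let $\mathbf c\in\R^{10}$ be the vector of coefficients in (4.2). Consider the ten numbers
$$
\big(\Xi-\Xi^0,\ \ell-\ell_0,\ a-a_0,\ \dot\ell,\ \dot a,\ \ddot a\big)(t_0).\eqno{(4.9)}
$$
By (2.5), they are smooth functionals of the neck on $[t_0-1,t_0]$, and they vanish on $\Sigma^0$. Their first variations involve only $\phi$. So (4.9) equals $\mathsf M(\ell_0,a_0)\mathbf c+O(t_0^{-1-c_0})$, where $\mathsf M(\ell_0,a_0)=\mathsf M(0,1)+O(\eta)$.

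For $(\ell_0,a_0)=(0,1)$, formula (2.4) gives, in the rest time $t$,
\begin{align*}
\dl\Xi_*&=c_1+\big(tc_3+\tfrac12t^2\alpha+{\rm const}\cdot\alpha,\ 0\big),\\
\dl a_*&=c_2+t\alpha_0+{\rm const}\cdot\beta e^{\mu t},
\end{align*}
and the last constant is not zero. By the choice of $\kappa$, the matrix $\mathsf M(0,1)$ is triangular and invertible. The first six entries of (4.9) vanish, and the others are $O(\eta/t_0)$. Hence $|\mathbf c|\ls\eta/t_0$.

Apply the same linearization to all time derivatives of (2.5), placing the derivatives on $\kappa$. With a constant $c_g\ne0$, and with errors $O(\eta^2/t_0)$, we find
$$
\dot\ell=\alpha,\quad\dot a=\alpha_0+c_g\mu\beta,\quad\p_t^ja=c_g\mu^j\beta,\quad\p_t^j\ell=0\quad(j\ge2),\qquad\p_t^jh=0\quad(j\ge1).
$$
By (2.10), or by Lemma 2.1 if $t_0\le T_0$, we get $|\beta|\ls\eta^{3/2}/t_0$. This proves (4.6). It also shows that $(\alpha_0,\alpha)=(\dot a,\dot\ell)+O(\eta^{3/2}/t_0)$.

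The slice $t=t_0$ lies in $|t|\le\eta r$ in the rest coordinates. There, by (2.1), (2.2) and (4.2),
\begin{align*}
&|\phi|\ls\eta t_0^{-1}r\log\w r,\qquad|\p\phi|+|\p^2\phi|\ls\eta t_0^{-1}\log\w r,\\
&\p\phi=(\alpha_0,-\tfrac12\alpha)\log r+O(\eta/t_0)\qquad\text{on the ends, in Cartesian components}.
\end{align*}
Now (4.7) follows from (3.11) and (2.7). The change to the original coordinates produces a relative error $O(\eta)$, so (3.15) gives (4.8).\eop

The next lemma is the crucial estimate.

\medskip
{\bf Lemma 4.4.} {\it For $T_0\le t\le T$ we have $|\dot a|+|\dot\ell|\ls\eta^{3/2}t^{-1}$.}

\medskip
{\bf Proof.} Fix $t_1\in[T_0,T]$ and put $\rho=t_1^{c_0}$. Let $\varphi_\rho=\rho^{-2}\varphi(\cdot/\rho)$, where $\varphi$ is a radial mollifier supported in the unit disc. Let $t\in[t_1/2,t_1]$, and freeze the parameters at $t_0=t$. We compute
$$
I=\big(\varphi_\rho*\p(v-v^0)\big)(t,\xi(t))
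$$
in two ways. First, (4.8) gives
$$
I=\big(\dot a,-\tfrac12\dot\ell\big)(t)\log\rho+O\big(t^{-1}(1+\eta^{3/2}\log t)\big).\eqno{(4.10)}
$$

Second, by (3.6), replacing $v$ by $\mathcal U$ changes $I$ by $O(t^{-1+7\dl}\rho^{-1/2}+t^{-6/5})=O(t^{-1})$. Define
$$
\mathcal K(\tau,z,\ell,a)=\big(\p G(\tau)*\varphi_\rho*f_{\ell,a}\big)(z),
$$
with convolutions in space. Then, with $s=t-\tau$,
$$
I=\int_0^\infty\Big[\mathcal K\big(\tau,\xi(t)-\xi(s),\ell(s),a(s)\big)-\mathcal K\big(\tau,\tau\ell(t),\ell(t),a(t)\big)\Big]d\tau+O(t^{-1}).
$$
The differences between the arguments satisfy
$$
\xi(t)-\xi(s)-\tau\ell(t)=-\int_0^\tau(\tau-\tau')\dot\ell(t-\tau')d\tau'=O(\eta\tau^2/t),
$$
and $(\ell,a)(s)-(\ell,a)(t)=O(\eta\tau/t)$.

For $\tau\le10\rho$ we have $|\p_{\ell,a}\mathcal K|+\rho|\na_z\mathcal K|\ls\rho^{-2}$. So this range contributes $O(t^{-1})$.

For $\tau\ge10\rho$ and $|z|\le\eta\tau$, we have
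$$
\mathcal K=Q\,(\tau,-z)(\tau^2-|z|^2)^{-3/2}+\mathcal K',\qquad|\mathcal K'|+|\p_{\ell,a}\mathcal K'|+\tau|\na_z\mathcal K'|\ls\rho\tau^{-3}.
$$
To see this, split $f_{\ell,a}$ smoothly at radius $\tau/10$. For the inner part use Taylor's formula and (3.1). For the outer part use (3.1) and $\|\p G(\tau)*\varphi_\rho\|_{L^1}\ls(\tau/\rho)^{1/2}$, placing $\na_z$ on $f_{\ell,a}$.

Thus $\tau\ge t/2$ contributes $O(t^{-1})$. For $10\rho\le\tau\le t/2$ the integrand is
$$
\Big(-\f1{\tau^2}\int_0^\tau\dot a(t-\tau')d\tau',\ \f1{\tau^3}\int_0^\tau(\tau-\tau')\dot\ell(t-\tau')d\tau'\Big)+O\Big(\f{\eta^2}{t\tau}+\f\rho{t\tau^2}\Big).
$$
Exchanging the order of integration, we obtain
$$
I=-\int_0^{t/2}\f{(\dot a,-\f12\dot\ell)(t-\tau)}{\tau+\rho}d\tau+O\big(t^{-1}(1+\eta^2\log t)\big).\eqno{(4.11)}
$$

Let $\Theta_0$ vanish for $t\le t_1/2$ and increase linearly to $1$ at $t_1$. Put $\mathbf x=\Theta_0\cdot(\dot a,\dot\ell)$. Commuting $\Theta_0$ with the integral in (4.11) costs $O(\eta/t_1)$. So (4.10) and (4.11) give, for $0\le t\le t_1$,
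$$
\mathbf x(t)+\int_0^t\mathsf k(t-s)\mathbf x(s)ds=O\Big(\f1{t_1}\Big(\f1{\log t_1}+\eta^{3/2}\Big)\Big),\qquad\mathsf k(\tau)=\f1{(\tau+\rho)\log\rho}.\eqno{(4.12)}
$$

Let $\mathsf r$ be the resolvent kernel, defined by $\mathsf r+\mathsf k*\mathsf r=\mathsf k$. Then
$$
\f{\mathsf r(t)}{\mathsf k(t)}=1-\int_0^t\f{t+\rho}{t-s+\rho}\,\mathsf r(s)ds.
$$
The fraction under the integral is at least $1$ and is nonincreasing in $t$. As long as $\mathsf r\ge0$, it follows that $(\mathsf r/\mathsf k)'\ge-\mathsf k(0)\,\mathsf r/\mathsf k$. Hence $\mathsf r>0$ for all $t$, and the same identity gives $\int_0^\infty\mathsf r\le1$.

Therefore $|\mathbf x(t_1)|$ is at most twice the supremum of the right side of (4.12). Since we may assume $1/\log T_0\le\eta^2$, the lemma follows.\eop

\sect{\S 5. Global energy estimates and proof of Theorem 1.1}

The bound of Lemma 4.4 is not integrable in time. We control $\ell$ and $a-1$ by the conservation of energy instead.

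\medskip
{\bf Lemma 5.1.} {\it For $T_0\le t\le T$ we have $|\ell|^2+|a-1|^2\ls1/\log t$.}

\medskip
{\bf Proof.} The energy $\int_{\Sigma_s}(1-\mathsf v^2)^{-1/2}dA$, where $\mathsf v$ is the normal velocity, obeys a local conservation law. Fix $t$. For $0\le s\le t$ the surface is static near the cylinder $|x-\xi(t)|=2t$. So the energy inside this cylinder is constant on $[0,t]$. At $s=0$ it equals
$$
2\pi(2t)^2+2\pi\log t+O(1).
$$
On a graph the energy density is $1+\f12|\p u|^2+O(|\p u|^4)$. By (2.6)--(2.8), $\int_{5\le r\le2t}|\p u_\pm|^4dx\ls1$. The neck contributes $O(1)$. Hence
$$
\f12\sum_\pm\int_{5\le r\le2t}|\p u_\pm|^2dx=2\pi\log t+O(1).
$$

The function $u_++u_--2\log r$ is bounded on both $r=5$ and $r=2t$. Since $\log r$ is harmonic,
$$
\int_{5\le r\le2t}\na\log r\cdot\na(u_++u_--2\log r)\,dx=O(1).
$$
Expanding the square, we obtain
$$
\sum_\pm\int_{5\le r\le2t}\big(|\p_tu_\pm|^2+|\na(u_\pm-\log r)|^2\big)dx\ls1.
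$$
For $5\le r\le t^{1/2}$, (2.6)--(2.8) give
$$
\p_ru_\pm=\f ar+O(r^{-3}+t^{-1+\dl}),\qquad\p_tu_\pm=-a\,\ell\cdot\na\log|x-\xi|_\ell+O(r^{-3}+t^{-1+\dl}).
$$
The integral over this region is therefore at least $c(|\ell|^2+|a-1|^2)\log t-C$.\eop

{\bf Lemma 5.2.} {\it There is an absolute constant $C_*$ such that $|\p^jD\psi|\ls t^{C_*-1}$ for $j\le N$, $|x|\le t+M$ and $T_0\le t\le T$.}

\medskip
{\bf Proof.} In the parametrization (1.3), the area functional has a density $\mathcal L(X,\dot\Xi,Dw)$ with respect to $dt\,dA_\C$. It is smooth with uniformly bounded derivatives. For $r\ge3$ it is a fixed function of $X$ times $-(1+\p^ju\,\p_ju)^{1/2}$, where
$$
\na u=\na U_{0,1}+\na w,\qquad\p_tu=\p_tw\pm\dot h-\ell\cdot\na u.
$$
Regard $\Xi$ as given. The equation for $w$ is then $D^*\mathcal L'=0$, where primes denote derivatives in $Dw$. Put $\mathsf H=\mathcal L''$, $k=N+2$ and $\Phi=\p_t^kw$. Then
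$$
D^*(\mathsf HD\Phi)=-D^*\mathcal R,\qquad\mathcal R=[\p_t^{k-1},\mathsf H]D\p_tw+\p_t^{k-1}\big(\p_{\dot\Xi}\mathcal L'\cdot\ddot\Xi\big).\eqno{(5.1)}
$$

Cover $[t-1,t]\times\C$ by unit cubes $\mathcal Q$ with bounded overlap, and put
$$
m_1=\sup_{\mathcal Q}(r^{-1}+|Dw|+|\dot h|),\qquad m_2=\sup_{\mathcal Q}|D\p_tw|.
$$
We claim that
$$
m_1m_2\ls\eta/t.\eqno{(5.2)}
$$
For $r\le t^{c_0}$ we have $m_1\ls r^{-1}$, and (4.7) applies. For $r\ge t^{c_0}$ and $|x|\le t/2$, we have $m_1\ls t^{-c_0}$, and $m_2\ls\eta t^{-1+2\dl}$ by (2.12). For $t/2\le|x|\le t+M$, both factors are $O(\eta t^{-1/2})$ by (3.9). For $|x|\ge t+M$, both are $O(t^{-1})$. This proves (5.2).

On the ends the density is even in $\p u$. So $\mathsf H$ differs from its value at $\p u=0$ by a term which vanishes quadratically in $\p u$. On the neck, $m_1\sim1$. The Moser inequalities on $\mathcal Q$ and (2.7) therefore give
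$$
\|\p_t\mathsf H\|_{L^\infty(\mathcal Q)}\ls m_1m_2+\eta/t,\qquad\|\p_t\mathsf H\|_{H^{k-1}(\mathcal Q)}\ls m_1\big(1+\|Dw\|_{H^k(\mathcal Q)}\big).
$$
The commutator in $D^*\mathcal R$ distributes at most $k-1$ derivatives over $\p_t\mathsf H$ and $D\p_tw$. Using the Moser inequalities again, together with (5.2), we find
$$
\|\p_t\mathsf H\|_{L^\infty}\ls\f\eta t,\qquad\|D^*\mathcal R\|_{L^2(\mathcal Q)}\ls\f\eta t\big(1+\|Dw\|_{H^k(\mathcal Q)}\big).\eqno{(5.3)}
$$

Let $\varpi=(t+r)^{-4}$. Write $\iint$ for the integral over $[t-1,t]\times\C$, and put
$$
\mathcal A=1+\sum_{j\le k}\iint\varpi|\p^jDw|^2.
$$
The equation for $w$ is its static linearization plus a term whose $H^{k-1}(\mathcal Q)$ norm is $\ls\eta(1+\|Dw\|_{H^k(\mathcal Q)})$. The spatial part of the static linearization is uniformly elliptic. Interior elliptic estimates then replace spatial derivatives by time derivatives, two at a time. The lower order terms are absorbed by interpolation, since $\iint\varpi|Dw|^2\ls1$. Thus, for every $\gamma>0$,
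$$
\mathcal A\ls1+\iint\varpi|\p\Phi|^2,\qquad\iint\varpi\chi_1^2\Phi^2\le\gamma\mathcal A+C_{N,\gamma}.\eqno{(5.4)}
$$

The energy density of (5.1) is
$$
e=\p_t\Phi\,(\mathsf HD\Phi)^0-\tfrac12\mathsf HD\Phi\cdot D\Phi,
$$
where the superscript denotes the component dual to $\p_t\Phi$. It satisfies $e\ge c|\p\Phi|^2-C\chi_1^2\Phi^2$ with absolute constants. By (5.4), for a large constant $C_N$ the quantity $\mathcal E=C_N+\iint\varpi e$ satisfies
$$
\mathcal A\ls\mathcal E,\qquad\iint\varpi|D\Phi|^2\le C\mathcal E,
$$
with $C$ absolute.

Multiply (5.1) by $\varpi\p_t\Phi$ and integrate. Since $|\p\varpi|\le C\varpi/t$, (5.3) gives
$$
\mathcal E'\le(C_1+C'_N\eta)t^{-1}\mathcal E,
$$
where $C_1$ is absolute. Choose $\eta\le1/C_N'$. By Lemma 2.1, $\mathcal E(T_0)\ls1$, and hence $\mathcal A\ls t^{C_1+1}$. Sobolev's inequality on the cubes and (2.7) prove the lemma with $C_*=(C_1+1)/2+3$.\eop

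{\bf Proof of Theorem 1.1.} We first check that (2.7)--(2.9) improve. On $[0,T_0]$ they hold with $\eta/2$ by Lemma 2.1. On $[T_0,T]$ they also hold with $\eta/2$, once $\eta$ is small and $T_0$ is large:

(2.7) follows from Lemma 5.1, Lemma 4.4 and (4.6);

the first bound in (2.8) follows from (4.7) for $r\le t^{c_0}$, and from (3.7) for $r\ge t^{c_0}$;

the second bound in (2.8) follows from Lemma 5.2;

(2.9) follows from (3.8).

These estimates keep the surface uniformly timelike and bound its derivatives. So the solution can be continued as long as (2.10) holds.

By Lemma 2.1, there is an interval $\mathcal I\subset[-\la_0,\la_0]$ on which $|T_0\ddot a(T_0)|\le\eta^{3/2}$, and at whose endpoints $T_0\ddot a(T_0)$ takes the two values $\pm\eta^{3/2}$. Let $\mathcal I_\pm$ be the set of $\la\in\mathcal I$ for which $t\ddot a(t)$, $t\ge T_0$, first reaches the boundary of $[-\eta^{3/2},\eta^{3/2}]$ at $\pm\eta^{3/2}$. At such a time (4.6) gives
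$$
\f d{dt}(t\ddot a)=\pm\mu\eta^{3/2}+O(\eta^2),
$$
so the boundary is crossed transversally. By continuous dependence, $\mathcal I_+$ and $\mathcal I_-$ are relatively open in $\mathcal I$. They are disjoint, and each contains an endpoint. Since $\mathcal I$ is connected, some $\la\in\mathcal I$ belongs to neither. For this $\la$ the solution is global and smooth, and (2.7)--(2.10) hold for all time.

The bounds for $\dot\xi$, $\ddot\xi$, $Dw$ and $\p Dw$ now follow from (2.7), (2.11), (2.12) and Lemma 5.1, together with $u_\pm=U_{0,1}$ outside the cone.

Finally, $2h=(v_+-v_-)(t,\xi(t))$, and $v_+=v_-$ for $|x|\ge t+M$. Integrating (3.6) along a ray gives $|h|\ls\eta\w t^{-1/5}$. This completes the proof.\eop

\end{document}
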